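# Embedding general metrics into trees and the line with distortion polynomial in the optimum, with and without outliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose an $n$-point metric embeds into some tree with multiplicative distortion $c$. We find a tree embedding of distortion $O(c^4)$ in polynomial time. For the real line we obtain $O(c^{11})$. The best previous guarantee for both problems was $(c\log n)^{O(\sqrt{\log\Delta})}$, where $\Delta$ is the ratio of the largest to the smallest distance. Both results extend to inputs with outliers. In particular, if deleting $k$ points allows a tree embedding of distortion $c$, we delete $O(ck\log^3 n)$ points and achieve distortion $O(c^4)$.

## 1. Introduction

A metric $(X,d)$ embeds into $(T,\tau)$ with *distortion* $c$ if its points can be placed in $T$ so that $d\le\tau\le cd$, after scaling. It has a *$(k,c)$-embedding* if this holds after deleting at most $k$ points. Trees may contain Steiner points; these can be removed at the cost of a factor 8 [Gup01].

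Sidiropoulos and Wang [SW15] introduced embeddings with outliers. They treated isometries and additive error, and asked for algorithms for multiplicative distortion. For trees and the line, the basic question was unresolved even for $k=0$:

> If a general metric embeds with constant distortion, can an embedding of constant distortion be found in polynomial time?

### Previous results

**Trees.** Bădoiu, Indyk and Sidiropoulos [BIS07] obtain distortion $(c\log n)^{O(\sqrt{\log\Delta})}$. To my knowledge this has not been improved for general metrics. The bound is superpolylogarithmic even when $c=O(1)$ and $\Delta=n$. For unweighted graph metrics, $O(c)$ is achievable [BIS07, CDNRV12].

**The line.** Bădoiu, Chuzhoy, Indyk and Sidiropoulos [BCIS05] obtain $\Delta^{3/4}c^{O(1)}$ in general, and $c^{O(1)}$ when the input is a tree metric. Composing with [BIS07] gives $(c\log n)^{O(\sqrt{\log\Delta})}$. Nayyeri and Raichel [NR15] obtain $O(c)$ in time $\Delta^{O(c^2)}n^{O(1)}$, which can be exponential in the input length even for fixed $c$.

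**Outliers.** Chubarian and Sidiropoulos [CS20] compute an $(O(c^6k\log^{5/2}n),O(c^{13}))$-embedding into the line, for unweighted graphs only. For general metrics there are bicriteria algorithms for $\ell_2$ of unrestricted dimension [CS24] and for distributions over hierarchically separated trees [CFST26]. I know of no such result for a single tree or for the line.

### New results

All algorithms below are deterministic, accept arbitrary finite metrics, and run in time polynomial in the input length.

**Theorem 1.** If $X$ embeds into a tree with distortion $c$, one can compute a tree embedding of distortion $O(c^4)$.

**Theorem 2.** Given $k,c$ such that $X$ has a $(k,c)$-embedding into a tree, one can compute an $(O(ck\log^3n),\,O(c^4))$-embedding into a tree.

**Theorem 3.** If $X$ embeds into the line with distortion $c$, one can compute a line embedding of distortion $O(c^{11})$.

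**Theorem 4.** Given $k,c$ such that $X$ has a $(k,c)$-embedding into the line, one can compute an $(O((c\log^3n+c^{10})k),\,c^{O(1)})$-embedding into the line.

Every metric embeds efficiently into the line with distortion $O(n)$ [Mat90]. Theorems 1 and 3 therefore give approximation ratios $O(n^{3/4})$ and $O(n^{10/11})$ for every $\Delta$.

Two hardness results show that Theorem 3 has the right form, assuming P ≠ NP.

- Line distortion is hard to approximate within a fixed power of $n$ [BCIS05], so the exponent cannot be made arbitrarily close to 1.
- In any fixed dimension at least 3, it is NP-hard to distinguish constant distortion from $n^{\Omega(1)}$ [MS10], so no analogue holds there.

I do not claim that the exponents are optimal. Whether $O(c)$ is achievable for trees remains open.

### Approach

Building a tree scale by scale tends to lose a factor at every scale. We instead search for one *height function* on $X$. Once a root is chosen in each single-linkage cluster, the requirements on this function are linear. With suitably chosen roots, the errors from different scales form a geometric series and do not multiply.

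Several tools are borrowed.

- Recovering a tree from heights goes back to Farris and Gromov; see [ABFPT99].
- Our separation test resembles Manning's bottleneck criterion for quasi-trees [Man05].
- Section 5 uses region growing [GVY96], the round-or-cut method [CFLP00], and the standard contraction of very short distances.
- Section 6 uses tournament pivoting as in [ACN08]. Its orders are related to the approximate Robinson orders of [CS11].
- The last linear program in Section 7 follows the extend-and-threshold idea of [CS24].

## 2. Preliminaries

Losing a constant factor, assume that $c$ is an integer with $2\le c=O(n)$. In Theorems 1 and 3 we try every such $c$ and keep the best output.

Assume $n\ge2$ and put $\ell=\lceil\log_2n\rceil$. Scale $d$ so that all nonzero distances exceed 1. The *levels* are $i=0,\dots,m$, with $r_i=2^i$, where $m$ is least such that $r_m\ge\operatorname{diam}X$.

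An *$r$-chain* is a sequence of points whose consecutive $d$-distances are at most $r$. This defines *$r$-connected* sets and *$r$-components*.

We regard a tree $(T,\tau)$ as a continuous space and write $[a,b]$ for the segment from $a$ to $b$. We use two standard facts.

**(T1)** For any $v_0,\dots,v_q\in T$, we have $[v_0,v_q]\subseteq\bigcup_j[v_{j-1},v_j]$. So if all steps have $\tau$-length at most $s$, every point of $[v_0,v_q]$ is within $s/2$ of some $v_j$.

**(T2)** The point of $[a,b]$ nearest to $z$ is the *median* of $a,b,z$, and it lies on all three segments between them. Moreover,
$$\operatorname{def}(a,z,b):=\tau(a,z)+\tau(z,b)-\tau(a,b)=2\tau(z,[a,b]).$$

In Sections 3–5, fix $S\subseteq X$ with $|X\setminus S|\le k$, and a tree $T\supseteq S$ with $d\le\tau\le cd$ on $S$. The algorithm knows neither. Set
$$\Lambda=18c^2,\qquad E=8c^3,\qquad L=8cE=64c^4 .$$

## 3. Separators, gates and heights

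Let $W$ be $r$-connected and let $t,a,z\in W$. Say that $z$ *$r$-separates $t$ from $a$ in $W$* if every $cr$-chain in $W$ from $t$ to $a$ contains a point within $d$-distance $c^2r$ of $z$. This can be tested by graph search.

**Lemma 5.** Suppose $W\subseteq S$.

(a) If $\tau(z,[t,a])\le cr/2$, then $z$ $r$-separates $t$ from $a$ in $W$.

(b) If $z$ $r$-separates $t$ from $a$ in $W$, then $\tau(t,a)-\tau(t,z)\ge d(a,z)-3c^3r$.

*Proof.* (a) By (T1), every $cr$-chain from $t$ to $a$ comes within $\tau$-distance $c^2r/2$ of each point of $[t,a]$. So it comes within $c^2r$ of $z$.

(b) Let $N$ be the set of points of $W$ within $cr/2$ of $[t,a]$. By (T1), the closed balls of radius $cr/2$ around $N$ cover $[t,a]$. Since the segment is connected, $N$ contains a $cr$-chain from $t$ to $a$. Some point of this chain is within $\tau$-distance $c^3r$ of $z$. Hence $\operatorname{def}(t,z,a)\le2c^3r+cr\le3c^3r$, which gives the claim. ∎

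Let $Q$ be an $r$-chain from a point $s$ to a point of a set $A$. Let $q$ be the first point of $Q$ with $d(q,A)\le cr$. The *gate* of $Q$ in $A$ is a point $t\in A$ nearest to $q$ under $d$.

**Lemma 6.** Let $R$ be an $r$-chain in $A$ from the gate $t$ to a point $v$. If $Q\cup R\subseteq S$, then $\operatorname{def}(s,t,v)\le3c^2r$.

*Proof.* Let $p$ be the median of $s,t,v$. Then $p\in[s,t]\subseteq[s,q]\cup[q,t]$. If $p\in[q,t]$, then $\tau(t,p)\le c^2r$.

Otherwise $p$ is within $cr/2$ of a point $q'$ of $Q$ that occurs no later than $q$. Since $p\in[t,v]$, it is also within $cr/2$ of a point of $R\subseteq A$. Thus $d(q',A)\le cr$, so $q'=q$ and $\tau(t,p)\le c^2r+cr/2$. In both cases (T2) finishes the proof. ∎

### The tree of a height function

Let $h$ be a real $\Lambda$-Lipschitz function on $Y\subseteq X$. Put
$$g(u,v)=\tfrac12\big(h(u)+h(v)-L\,d(u,v)\big)\le\min\{h(u),h(v)\}.$$
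For $x\ne x'$, let $\mu(x,x')$ be the maximum, over all sequences in $Y$ from $x$ to $x'$, of the smallest value of $g$ on a step. It is attained by a sequence of distinct points and is computable in polynomial time. Clearly
$$\mu(x,x')\le\min\{h(x),h(x')\},\qquad \mu(x,x')\ge\min\{\mu(x,z),\mu(z,x')\}.$$

Take a half-line $(-\infty,h(x)]$ for each $x$, and glue those of $x$ and $x'$ along $(-\infty,\mu(x,x')]$. The result is a tree, in which the tips are at distance
$$\sigma(x,x')=h(x)+h(x')-2\mu(x,x').$$
The one-step sequence shows that $\sigma\le Ld$. The next lemma will give $\sigma\ge d/6$.

Let $P$ be a sequence of distinct points from $x$ to $x'\neq x$. Write $P_i$ for the $r_i$-component of the set $P$ that contains $x$. Call level $i$ *relevant* if $d(x,x')/n\le r_i<2d(x,x')$. At most $\ell+1$ levels are relevant.

**Lemma 7.** Suppose $P\subseteq S$ and $h$ is $\Lambda$-Lipschitz on $P$. Suppose that for each relevant $i$ there are an $r_i$-connected set $W_i$, with $P_i\subseteq W_i\subseteq S$, and a point $t_i\in W_i$, such that
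$$h(a)-h(z)\ge\tfrac12d(a,z)-Er_i\tag{1}$$
whenever $a,z\in P_i$ and $z$ $r_i$-separates $t_i$ from $a$ in $W_i$. Then
$$\delta:=h(x)+h(x')-2\min_{\text{steps }uv\text{ of }P}g(u,v)\ \ge\ d(x,x')/6 .$$

*Proof.* Write $D=d(x,x')$ and suppose $\delta<D/6$. Add a constant to $h$ so that the minimum of $g$ over the steps is 0. Then $h\ge0$ on $P$ and $\delta=h(x)+h(x')$.

Call a step *crossing* if its segment in $T$ meets $[x,x']$. The crossing segments cover $[x,x']$. Let $uv$ be a crossing step of largest $\tau$-length $\lambda$. Since $g(u,v)\ge0$,
$$8E\lambda\le L\,d(u,v)\le h(u)+h(v).\tag{2}$$

We first locate $\lambda$. The covering gives $\lambda\ge D/n$. Since $[u,v]$ meets $[x,x']$, we have $\tau(x,u)+\tau(x',v)\le cD+\lambda$. So (2) and the Lipschitz bound give
$$64c^3\lambda\le\delta+18c^2(cD+\lambda),$$
and hence $\lambda\le D$. The level $i$ with $\lambda\le r_i<2\lambda$ is therefore relevant. Write $r=r_i$ and $t=t_i$.

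Let $N$ be the set of endpoints of crossing steps. It contains $x$ and $x'$. The union of the crossing segments is connected, and two intersecting crossing segments have endpoints within $\lambda$ of each other. So $N$ is $r$-connected, and $N\subseteq P_i$.

Every $z\in N$ lies within $\lambda\le cr/2$ of $[x,x']\subseteq[t,x]\cup[t,x']$. By Lemma 5(a), $z$ separates $t$ from $x$ or from $x'$. By (1), $h(z)\le\delta+Er$. Applying this to $u$ and $v$ in (2) gives $4Er\le2\delta+2Er$, that is, $Er\le\delta$.

Finally, the median of $t,x,x'$ lies on $[x,x']$, so some $z\in N$ is within $\lambda/2$ of it. This $z$ separates $t$ from both $x$ and $x'$. Adding the two instances of (1) gives
$$\delta\ge h(x)+h(x')-2h(z)\ge D/2-2Er\ge D/2-2\delta .$$
This contradicts $\delta<D/6$. ∎

## 4. Proof of Theorem 1

Here $S=X$. A *level-$i$ cluster* is an $r_i$-component of $X$. Level-0 clusters are singletons, and $X$ is the only level-$m$ cluster.

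**Step 1: choose roots.** The root of $X$ is arbitrary. Proceed downward. For a level-$(j-1)$ cluster $A$ inside a level-$j$ cluster $B$, take an $r_j$-chain $Q_A$ from the root of $B$ to a point of $A$. The root of $A$ is the gate of $Q_A$ in $A$.

Write $t_i(v)$ for the root of the level-$i$ cluster containing $v$. Thus $t_0(v)=v$.

**Step 2: solve for heights.** Find a $\Lambda$-Lipschitz function $h:X\to\mathbb R$ such that
$$h(a)-h(z)\ge d(a,z)-Er_i\tag{3}$$
whenever $a,z$ lie in a level-$i$ cluster $B$ and $z$ $r_i$-separates the root of $B$ from $a$ in $B$. This is a polynomial-size system of difference constraints.

**Step 3.** Output the tree of $h$.

Suppose the system is feasible. Lemma 7 then applies to every $P$, with $W_i$ the level-$i$ cluster of its first point. So $d/6\le\sigma\le Ld$, and the distortion is at most $384c^4$.

To prove feasibility, define
$$h^*(v)=\sum_{j=1}^m\tau\big(t_j(v),t_{j-1}(v)\big).$$
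The first $i$ terms telescope:
$$\sum_{j\le i}\tau(t_j(v),t_{j-1}(v))=\tau(t_i(v),v)+\sum_{j\le i}\operatorname{def}(t_j(v),t_{j-1}(v),v).\tag{4}$$
By Lemma 6, the last sum lies in $[0,6c^2r_i]$. The terms of $h^*$ with $j>i$ are constant on each level-$i$ cluster. So for $a,z$ in a level-$i$ cluster with root $t$,
$$\big|h^*(a)-h^*(z)-\tau(t,a)+\tau(t,z)\big|\le6c^2r_i .\tag{5}$$

Inequality (3) for $h^*$ now follows from Lemma 5(b), since $3c^3+6c^2\le E$. For the Lipschitz bound, choose $i$ with $d(a,z)\le r_i<2d(a,z)$. Then (5) gives $|h^*(a)-h^*(z)|\le(c+12c^2)d(a,z)\le\Lambda d(a,z)$. ∎

## 5. Proof of Theorem 2

With outliers, the chains used above may leave $S$. We keep fractional deletion variables $y_v$ and use only chains of small total weight. Write $y(W)=\sum_{v\in W}y_v$.

### 5.1 Decomposing nested graphs

The cost in the following lemma does not depend on the number of graphs.

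**Lemma 8.** Let $G_0\subseteq\dots\subseteq G_q$ be graphs on a set $V$ with $|V|\le n$. Let $y\ge0$ and $\varepsilon>0$. One can compute $V\supseteq V_q\supseteq\dots\supseteq V_0$ such that:

- $|V\setminus V_0|=O(\ell^2y(V)/\varepsilon)$;
- any two vertices (possibly equal) of a component of $G_i[V_i]$ are joined in that component by a path $P$ with $y(P)\le\varepsilon$.

*Proof.* Assume $y(V)>0$, since otherwise nothing needs to be deleted. Add $y(V)/|V|$ to every weight. This doubles the total and ensures $y_v\ge y(V)/(2n)$ for the new weights. Put $\alpha=\varepsilon/(4\ell+4)$ and delete the at most $y(V)/\alpha$ vertices of weight above $\alpha$.

Process $i=q,\dots,0$. Let $\operatorname{dist}$ denote the minimum weight of a path, endpoints included, in $G_i$ restricted to the remaining vertices. While some component $K$ contains $a,b$ with $\operatorname{dist}(a,b)>\varepsilon$, do the following.

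Let $U_\theta=\{v:\operatorname{dist}(a,v)\le\theta\}$. The balls of radius $\varepsilon/2$ about $a$ and $b$ are disjoint, so we may assume $|U_{\varepsilon/2}|\le|K|/2$. Since $y(U_\alpha)\ge y(V)/(2n)$, some odd $j\le2\ell+1$ satisfies
$$y(U_{(j+2)\alpha})\le2y(U_{j\alpha}).$$

For $\theta\in[j\alpha,(j+1)\alpha)$, let $\partial U_\theta$ be the set of remaining vertices outside $U_\theta$ that have a neighbour in it. Each $v\in\partial U_\theta$ satisfies
$$\operatorname{dist}(a,v)-y_v\le\theta<\operatorname{dist}(a,v),$$
and so lies in $U_{(j+2)\alpha}$. Averaging over $\theta$ gives a value with $|\partial U_\theta|\le2y(U_\theta)/\alpha$. Delete this nonempty boundary, and charge $2y_v/\alpha$ to each $v\in U_\theta$.

When no such pair remains, let $V_i$ be the remaining set. Components only shrink during the whole process. Since $\theta\le\varepsilon/2$, the component of a vertex at least halves whenever that vertex is charged. So each vertex is charged at most $\ell$ times. ∎

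### 5.2 A target point

We use variables $y_v$ and $f_{s,t,j}(v)$, for $s,t,v\in X$ and $1\le j\le m$. We first define a point $(y^*,f^*)$ that will satisfy every inequality the algorithm generates. Let $y^*$ be the indicator of $X\setminus S$.

Let $\rho$ be the shortest-path metric of the complete graph on $X$ with lengths $\tau$ inside $S$ and $cd$ elsewhere. Then $d\le\rho\le cd$. Also $\rho=\tau$ on $S$, because a detour through $X\setminus S$ between $a,b\in S$ has length at least $c\,d(a,b)\ge\tau(a,b)$. In this section $\operatorname{def}$ is computed with $\rho$. The function $\operatorname{def}(s,t,\cdot)$ is nonnegative and $2c$-Lipschitz.

Let $d_j$ be the shortest-path pseudometric obtained from $d$ by setting all distances at most $r_j/n$ to zero. Then $d_j\ge d-r_j$. Define
$$e_{s,t,j}(v)=\max\Big\{0,\ \min_{w\in X}\big[\operatorname{def}(s,t,w)+2c\,d_j(v,w)\big]-3c^2r_j\Big\}.$$
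The inner minimum lies between $\operatorname{def}(s,t,v)-2cr_j$ and $\operatorname{def}(s,t,v)$. We obtain:

- **(e1)** $0\le\operatorname{def}(s,t,v)-e_{s,t,j}(v)\le4c^2r_j$;
- **(e2)** $e_{s,t,j}(v)=0$ if $\operatorname{def}(s,t,v)\le3c^2r_j$;
- **(e3)** $e_{s,t,j}$ is $2c$-Lipschitz with respect to $d_j$.

Set $f^*_{s,t,j}(v)=\rho(s,t)-e_{s,t,j}(v)$.

### 5.3 The round-or-cut procedure

Call a linear inequality *valid* if $(y^*,f^*)$ satisfies it. Given any rational point $(y,f)$, the procedure below either outputs the desired embedding or returns a valid inequality that $(y,f)$ violates. To *check* an inequality means to return it if it is violated.

Put $\varepsilon=1/(24c\ell)$, and call a chain $P$ *light* if $y(P)\le\varepsilon$.

**Step 1: clusters and roots.** Check $y\ge0$ and $y(X)\le k$. Apply Lemma 8 to the graphs $G_i$ that join points at distance at most $r_i$. The level-$i$ clusters are now the components of $G_i[V_i]$. They are nested.

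Choose roots as in Section 4, taking every chain $Q_A$ light. For $v\in V_0$, let $R_i(v)$ be a light $r_i$-chain from $t_i(v)$ to $v$ inside their level-$i$ cluster. Put
$$Z_j(v)=Q_A\cup R_{j-1}(v),$$
where $A$ is the level-$(j-1)$ cluster of $v$. For $v,a,z\in V_0$ define the linear forms
$$h(v)=\sum_{j=1}^m f_{t_j(v),t_{j-1}(v),j}(v),\qquad 
\omega_i(a,z)=\sum_{i<j\le\min(m,i+\ell)}\big(y(Z_j(a))+y(Z_j(z))\big).$$
At the given point, $\omega_i\le4\ell\varepsilon$. Write $h^*$ and $\omega_i^*$ for the values of these forms at $(y^*,f^*)$.

**Claim.** If $a,z\in V_0$ lie in a level-$i$ cluster with root $t$, then
$$\big|h^*(a)-h^*(z)-\rho(t,a)+\rho(t,z)\big|\le8c^2r_i+2c\,d(a,z)\,\omega_i^*(a,z).\tag{6}$$

*Proof.* By identity (4) for $\rho$, together with (e1), the terms of $h^*(v)$ with $j\le i$ sum to $\rho(t,v)$ plus a number in $[0,8c^2r_i]$. This holds for $v=a$ and $v=z$.

For $j>i$, the points $a$ and $z$ have the same roots at levels $j$ and $j-1$. So their $j$-th terms differ by $|e(a)-e(z)|$ for a single function $e$. There are three cases.

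- If $j>i+\ell$, then $d_j(a,z)=0$, and the difference vanishes by (e3).
- If $Z_j(a)\cup Z_j(z)\subseteq S$, it vanishes by Lemma 6 and (e2).
- Otherwise it is at most $2c\,d(a,z)$, and level $j$ contributes at least 1 to $\omega^*_i(a,z)$. ∎

The claim gives two families of valid inequalities. First, if $a,z\in V_0$ and $d(a,z)\le r_i<2d(a,z)$, then
$$h(a)-h(z)\le\big(17c^2+2c\,\omega_i(a,z)\big)d(a,z).\tag{7}$$
Second, let $a,z\in V_0$ lie in a level-$i$ cluster with root $t$, and suppose $z$ $r_i$-separates $t$ from $a$ in some $r_i$-connected set $W$. Then
$$h(a)-h(z)\ge\big(1-2c\,y(W)-2c\,\omega_i(a,z)\big)d(a,z)-Er_i.\tag{8}$$
If $W\subseteq S$, the validity of (8) follows from (6) and Lemma 5(b), since $3c^3+8c^2\le E$. Otherwise $y^*(W)\ge1$, and it follows from (6) and $\rho(t,a)-\rho(t,z)\ge-c\,d(a,z)$.

**Step 2: try to round.** Check all inequalities (7). If they hold, $h$ is $\Lambda$-Lipschitz on $V_0$.

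Form $g$ from $h$. For each value $\gamma$ of $g$, consider the graph on $V_0$ with edge set $\{uv:g(u,v)\ge\gamma\}$. These graphs are nested. Apply Lemma 8 to them, and let $Y$ be the final remaining set. The two applications together give
$$|X\setminus Y|=O(\ell^2k/\varepsilon)=O(ck\log^3n).$$
Compute the tree metric $\sigma$ of $h|_Y$. If $\sigma\ge d/6$ on $Y$, output it. Its distortion is at most $384c^4$.

**Step 3: otherwise, cut.** Take $x,x'\in Y$ with $\sigma(x,x')<d(x,x')/6$. They are connected within $Y$ in the graph with threshold $\mu(x,x')$. Lemma 8 therefore supplies a light simple path $P\subseteq V_0$ from $x$ to $x'$ whose steps all have $g\ge\mu(x,x')$. This path violates the conclusion of Lemma 7.

For each relevant level $i$, put $W_i=P_i\cup R_i(x)$. This set is $r_i$-connected, lies in the level-$i$ cluster of $x$, and contains its root. It has weight at most $2\varepsilon$. Check (8) with $W=W_i$ for all applicable $a,z\in P_i$.

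If all checks pass, then (1) holds, because $2c(2\varepsilon+4\ell\varepsilon)\le\frac12$. By Lemma 7, the set
$$U=P\cup\bigcup_{i\text{ relevant}}R_i(x)$$
cannot be contained in $S$. So $y(U)\ge1$ is valid. It is violated, since $y(U)\le(\ell+2)\varepsilon<1$. Return it.

### 5.4 Conclusion

Every returned inequality has polynomial encoding length, with a bound that does not depend on the query point. Let $\mathcal P$ be the polyhedron defined by all inequalities that the procedure can return. It is nonempty, since it contains $(y^*,f^*)$.

Given a separation oracle for a nonempty polyhedron with such an encoding bound, the ellipsoid method finds a point of it in polynomial time [GLS88, Chapter 6]. Run it with our procedure as the oracle. Either some call outputs an embedding, or we obtain a point of $\mathcal P$. At that point the procedure cannot return a violated inequality, so it outputs an embedding. ∎

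## 6. Proof of Theorem 3

A tournament on $X$ is *$C$-consistent* if
$$u\to z\to v\quad\Longrightarrow\quad\max\{d(u,z),d(z,v)\}\le C\,d(u,v).$$
A linear order is *$M$-monotone* if every interval $\{w:u\preceq w\preceq v\}$ has diameter at most $M\,d(u,v)$. Here $C,M\ge1$.

**Lemma 9.** If a $C$-consistent tournament exists, one can compute a $2C^3$-monotone order.

*Proof.* Use one Boolean variable for the direction of each pair. Consistency forbids certain pairs of arcs, so a consistent tournament can be found by 2-SAT.

Now run quicksort: choose any pivot, put its in-neighbours on the left and its out-neighbours on the right, and recurse. In the resulting binary search tree, the order agrees with the tournament on every ancestor–descendant pair.

Let $u\prec v$ have lowest common ancestor $z$. Then $z$ lies in the interval from $u$ to $v$ and is an ancestor of all its other points. In particular, $d(u,z),d(z,v)\le C\,d(u,v)$.

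Suppose $u\prec w\prec z$, and let $z'$ be the lowest common ancestor of $u$ and $w$. Either $u=z'$ or $u\to z'\to z$. Likewise, either $z'=w$ or $z'\to w\to z$. Hence
$$d(w,z)\le C\,d(z',z)\le C^2d(u,z)\le C^3d(u,v).$$
The case $z\prec w\prec v$ is symmetric. So the whole interval lies within $C^3d(u,v)$ of $z$. ∎

**Lemma 10.** Suppose $X$ embeds into the line with distortion $c$, and $\prec$ is any $M$-monotone order. Place the points on the line in this order, with consecutive points at their $d$-distance. This embedding is non-contracting and expands distances by at most $10c^2M^3$.

*Proof.* Non-contraction is the triangle inequality. Let $\varphi$ be a non-contracting line embedding with expansion at most $c$. Fix $u\prec v$ and let $I$ be their interval. A *gap* is a pair of points of $I$ that are adjacent in the $\varphi$-order of $I$.

Let $a\prec a'$ be $\prec$-consecutive in $I$. Walk from $a$ to $a'$ in the $\varphi$-order of $I$. Some gap $\{p,q\}$ on this walk has $p\preceq a\prec a'\preceq q$. Charge $d(a,a')$ to it. By monotonicity, $d(a,a')\le M\gamma$, where $\gamma=|\varphi(p)-\varphi(q)|$.

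Fix a gap, and consider the pairs charged to it with $s<d(a,a')\le2s$. By monotonicity, their left points $a$ are pairwise more than $s/M$ apart. The images $\varphi(a)$ all lie within $2cs$ of a fixed endpoint of the gap. So there are at most $4cM+1\le5cM$ such pairs.

Summing over $s=M\gamma/2,M\gamma/4,\dots$ shows that the gap receives at most $10cM^2\gamma$. The gap lengths sum to at most $c\operatorname{diam}I\le cM\,d(u,v)$. ∎

The order of a line embedding of distortion $c$ is a $c$-consistent tournament. Lemmas 9 and 10 therefore give distortion at most $80c^{11}$, proving Theorem 3. ∎

## 7. Proof of Theorem 4

First apply Theorem 2, and replace the input by the resulting tree metric. So we may assume that $(X,d)$ lies isometrically in a known tree, and that a set $S$ missing at most $k$ points embeds into the line with distortion $C=384c^5$. Rescale as in Section 2, and put $\kappa=4C$.

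A *fork* in $Y\subseteq X$ is a triple $x,x',z\in Y$, with median $p$ and $s=d(z,p)>0$, such that:

- $d(x,p),\,d(x',p)\ge\kappa s$;
- $x$ and $x'$ are joined by an $(s/\kappa)$-chain in $Y$.

Forks can be found by enumeration.

**Lemma 11.** From a fork in $Y$ one can compute at most $2\kappa^2+2$ points of $Y$ that do not embed into the line with distortion $C$.

*Proof.* Let $r=s/\kappa$. For each integer $j$ with $|j|\le\kappa^2$, consider the point of $[x,x']$ at signed distance $jr$ from $p$. By (T1), we can choose $a_j\in Y$ within $r/2$ of it. Then
$$\big|d(z,a_j)-s-|j|r\big|\le r/2,\qquad\big|d(a_j,a_{j'})-|j-j'|r\big|\le r.$$

Suppose $\varphi$ embeds $z$ and the $a_j$ without contraction and with expansion at most $C$, where $\varphi(z)=0$. Consecutive values $\varphi(a_j)$ differ by at most $2Cr<s-r/2$. So they all have the same sign, say positive.

We have $\varphi(a_0)\le2Cs$ and $\varphi(a_{\pm\kappa^2})\ge4Cs$. Hence there are $j\ge0\ge j'$ with both $\varphi(a_j)$ and $\varphi(a_{j'})$ within $Cr$ of $4Cs$. Then $d(a_j,a_{j'})\le2Cr$, so $j\le2C+1$. This gives $\varphi(a_j)\le C\,d(z,a_j)\le2Cs$, a contradiction. ∎

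Delete such sets until the remaining set $Y$ has no fork. Each deleted set contains a point outside $S$, so this removes $O(c^{10}k)$ points.

**Lemma 12.** A fork-free set $Y$ has an $O(\kappa^4)$-consistent tournament.

*Proof.* Let $\beta(x,x')$ be the least $r$ for which $x$ and $x'$ are joined by an $r$-chain in $Y$. This is an ultrametric, and $\beta\le d$.

*Step 1: components are close to segments.* Let $B$ be an $r$-component, and let $a,b\in B$ realize its diameter. We claim that $B$ lies within $2\kappa^2r$ of $[a,b]$.

Suppose $z\in B$ does not, and let $p$ be the median of $a,b,z$. By the choice of $a,b$, we have $d(a,p),d(b,p)\ge d(z,p)>2\kappa^2r$. By (T1), some $z'\in B$ is within $r/2$ of the point of $[p,z]$ at distance $(\kappa+\frac12)r$ from $p$. Then $a,b,z'$ have median $p$, and $\kappa r\le d(z',p)\le(\kappa+1)r$. They form a fork, a contradiction.

Projection onto $[a,b]$ therefore gives a map $\pi_B:B\to\mathbb R$ that preserves distances up to additive error $4\kappa^2r$ and never increases them.

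*Step 2: align the projections.* Let $A\subseteq B$ be components at scales $r_{i-1}$ and $r_i$. On $A$, the distances induced by $\pi_A$ and $\pi_B$ differ by at most $\eta=4\kappa^2r_i$. We can translate and reflect $\pi_A$ so that $|\pi_A-\pi_B|\le2\eta$ on $A$.

To see this, let $u$ and $v$ minimize and maximize $\pi_B$ on $A$. Arrange that $\pi_A(u)=\pi_B(u)$, take this value as the origin, and arrange that $\pi_A(v)\ge0$. If $\pi_A(x)\ge0$, the error at $x$ is at most $\eta$. Otherwise
$$\pi_B(v)-\eta-\pi_A(x)\le\pi_A(v)-\pi_A(x)\le\pi_B(v)-\pi_B(x)+\eta,$$
so $0\le\pi_B(x)-\pi_A(x)\le2\eta$.

Align the projections from the top level down, and let $h(x)$ be the value at the level-0 component $\{x\}$. Then $|h-\pi_B|\le16\kappa^2r_i$ on each $r_i$-component $B$. Take $i$ with $\beta(x,x')\le r_i<2\beta(x,x')$ and put $H=72\kappa^2$. We obtain
$$\big|\,|h(x)-h(x')|-d(x,x')\big|\le H\beta(x,x').\tag{9}$$
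In particular, $h$ is $2H$-Lipschitz.

*Step 3: the tournament.* For $x\ne x'$, put $r=\beta(x,x')$, and let $A,A'$ be their $r/(2\kappa)$-components. Let $[\alpha_0,\alpha_1]$ and $[\alpha_0',\alpha_1']$ be the smallest intervals containing $h(A)$ and $h(A')$. Orient $x\to x'$ if $\alpha_0+\alpha_1<\alpha'_0+\alpha'_1$, breaking ties by a fixed order on subsets of $Y$.

Call the pair *far* if $d(x,x')\ge11\kappa Hr$. We claim that far pairs are oriented by increasing $h$.

Put $J=5\kappa H$. Suppose a far pair has $h(x)<h(x')$ but $x'\to x$. By (9) and the orientation rule,
$$\alpha_1'-\alpha_0\ge2Jr\qquad\text{and}\qquad\alpha_1-\alpha_0'\ge2Jr.$$
This pair of inequalities is symmetric in $A$ and $A'$. Adding them, we may assume $\alpha_1-\alpha_0\ge2Jr$. The interval $[\alpha_0+Jr,\alpha_1-Jr]$ is then nonempty and meets $[\alpha'_0,\alpha_1']$. Since $A'$ is $r$-connected and $h$ is $2H$-Lipschitz, some $z\in A'$ satisfies
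$$\alpha_0+(J-H)r\le h(z)\le\alpha_1-(J-H)r.$$

Choose $x_0,x_1\in A$ with $h(x_0)=\alpha_0$ and $h(x_1)=\alpha_1$. Let $p$ be the median of $x_0,x_1,z$, and let $s=d(z,p)$. The three points have mutual $\beta$-distances at most $r$. Therefore:

- By (9) and (T2), $s\le\frac32Hr$.
- Since $d(z,A)\ge r$ and $p$ is within $r/(4\kappa)$ of $A$, we have $s\ge r/2$. So $A$ is $(s/\kappa)$-connected.
- By (9), both $d(x_0,p)$ and $d(x_1,p)$ are at least $(J-2H)r-s\ge\kappa s$.

So $x_0,x_1,z$ form a fork. This contradiction proves the claim.

*Step 4: consistency.* Let $z,x,x'$ be distinct, put $\delta=d(x,x')$, and suppose $d(z,x)>23\kappa^2H\delta$. It suffices to show that $z$ has the same orientation towards $x$ and towards $x'$.

If $\delta\le\beta(z,x)/(2\kappa)$, then $\beta(z,x')=\beta(z,x)$, and both comparisons use the same two components.

Otherwise $\beta(z,x),\beta(z,x')\le2\kappa\delta$, so both pairs are far. By (9), $|h(z)-h(x)|>2H\delta\ge|h(x)-h(x')|$. Step 3 then shows that the orientations agree. ∎

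**Completing the proof.** Lemmas 12 and 9 let us compute an $M$-monotone order on $Y$, with $M=c^{O(1)}$. Put $D=10C^2M^3$. Solve the following linear program in the variables $\psi(v)$ and $y_v\ge0$: minimize $y(Y)$ subject to
$$0\le\psi(v)-\psi(u)\le DM\,d(u,v),\qquad\psi(v)-\psi(u)\ge(1-y_u-y_v)\,d(u,v)\qquad(u\prec v).$$

Its value is at most $k$. To see this, let $y$ be the indicator of $Y\setminus S$. If $S\cap Y$ is empty, take $\psi=0$. Otherwise Lemma 10 gives an increasing, non-contracting, $D$-Lipschitz map $\psi_0$ on $S\cap Y$. With $\operatorname{diam}\emptyset=0$, set
$$\psi(v)=\max_{s\in S\cap Y}\big(\psi_0(s)-D\operatorname{diam}\{w\in Y:v\preceq w\preceq s\}\big).$$
This function is nondecreasing and extends $\psi_0$. From $u$ to $v$ it increases by at most $D$ times the diameter of their interval, which is at most $DM\,d(u,v)$. So $(\psi,y)$ is feasible.

In an optimal solution, delete the at most $4k$ points with $y_v\ge\frac14$. On the remaining points, $\psi$ has distortion at most $2DM=c^{O(1)}$. In total we have deleted $O(ck\log^3n)+O(c^{10}k)+4k$ points. ∎

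## References

- [ABFPT99] R. Agarwala, V. Bafna, M. Farach, M. Paterson, M. Thorup. On the approximability of numerical taxonomy. *SIAM J. Comput.*, 1999.
- [ACN08] N. Ailon, M. Charikar, A. Newman. Aggregating inconsistent information: ranking and clustering. *J. ACM*, 2008.
- [BCIS05] M. Bădoiu, J. Chuzhoy, P. Indyk, A. Sidiropoulos. Low-distortion embeddings of general metrics into the line. STOC 2005.
- [BIS07] M. Bădoiu, P. Indyk, A. Sidiropoulos. Approximation algorithms for embedding general metrics into trees. SODA 2007.
- [CDNRV12] V. Chepoi, F. Dragan, I. Newman, Y. Rabinovich, Y. Vaxès. Constant approximation algorithms for embedding graph metrics into trees and outerplanar graphs. arXiv:1007.0489.
- [CFLP00] R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA 2000.
- [CFST26] S. Chawla, A. Filtser, K. Sheridan, Y. Trachtenberg. Bi-Lipschitz extensions and outlier embeddings into trees. arXiv:2601.15470.
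- [CS11] V. Chepoi, M. Seston. An approximation algorithm for $\ell_\infty$-fitting Robinson structures to distances. arXiv:0902.1261.
- [CS20] K. Chubarian, A. Sidiropoulos. Computing bi-Lipschitz outlier embeddings into the line. arXiv:2002.10039.
- [CS24] S. Chawla, K. Sheridan. Composition of nested embeddings with an application to outlier removal. SODA 2024; arXiv:2306.11604.
- [GLS88] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
- [Gup01] A. Gupta. Steiner points in tree metrics don't (really) help. SODA 2001.
- [GVY96] N. Garg, V. Vazirani, M. Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. *SIAM J. Comput.*, 1996.
- [Man05] J. Manning. Geometry of pseudocharacters. *Geom. Topol.*, 2005.
- [Mat90] J. Matoušek. Bi-Lipschitz embeddings into low-dimensional Euclidean spaces. *Comment. Math. Univ. Carolin.*, 1990.
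- [MS10] J. Matoušek, A. Sidiropoulos. Inapproximability for metric embeddings into $\mathbb R^d$. *Trans. AMS*, 2010.
- [NR15] A. Nayyeri, B. Raichel. Reality distortion: exact and approximate algorithms for embedding into the line. FOCS 2015.
- [SW15] A. Sidiropoulos, Y. Wang. Metric embeddings with outliers. arXiv:1508.03600. Conference version with D. Wang, SODA 2017.
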